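\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The Graham--H\"aggkvist conjecture in dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for large $n$, every $2n$-regular graph on $O(n)$ vertices decomposes into copies of any given tree with $n$ edges. This proves the conjecture of Graham and H\"aggkvist for all dense graphs. Such a result for all trees was previously known for complete and for quasirandom graphs.
\end{abstract}

\section{Introduction}

The following conjecture (see \cite{Hag}) asserts that the only property of $K_{2n+1}$ needed in Ringel's conjecture is its degree.

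\step{The Graham--H\"aggkvist Conjecture.} Every $2n$-regular graph can be decomposed into copies of any given tree with $n$ edges.

\medskip
We prove it for dense graphs, with no assumption on the tree or on the structure of the graph.

\begin{theo}\label{main}
For every $\alpha>0$ there is $n_0$ such that, for all $n\ge n_0$, every $2n$-regular graph on at most $n/\alpha$ vertices can be decomposed into copies of any given tree with $n$ edges.
\end{theo}

The graph may be bipartite, and may have cut vertices or cuts with just two edges. In the absence of sparse cuts, approximate regularity is enough.

\begin{theo}\label{main2}
For every $\alpha>0$ there are $\xi>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $G$ have $N\le n/\alpha$ vertices, $nN$ edges and all degrees $(2\pm\xi)n$. Suppose that $e(U,V(G)\sm U)\ge\alpha|U|(N-|U|)$ for all $U\subseteq V(G)$. Then $G$ can be decomposed into copies of any given tree with $n$ edges.
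\end{theo}

Ringel's conjecture was proved for large $n$ by Montgomery, Pokrovskiy and Sudakov \cite{MPS}, and independently by Keevash and Staden \cite{KS}. The theorem of \cite{KS} covers all dense quasirandom graphs, and is the closest earlier result. Such graphs satisfy the cut condition above, so that theorem is a special case of Theorem \ref{main2}.

For general regular graphs the conjecture was known in special cases. An Eulerian orientation and K\"onig's theorem always give a decomposition into \emph{homomorphic} images of the tree. These are true copies when the girth exceeds the diameter of the tree, as was shown by Snevily \cite{Sne}. For particular trees, such as double stars and paths, see \cite{JTT,KL}. Condon, Kim, K\"uhn and Osthus \cite{CKKO} found approximate decompositions into bounded degree trees at densities above $1/2$, and Montgomery, M\"uyesser, Pokrovskiy and Sudakov \cite{MMPS} found approximate decompositions of all regular graphs into long paths. The exact results of \cite{JKKO,ABCT,ABCHPT} allow families of different trees, but need a quasirandom host and a bound on the maximum degree.

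Our proof borrows several ideas. The division into small stars, large stars and paths comes from \cite{MPS,KS}. From \cite{KS} we also take the placement of one tree vertex in all copies by a perfect matching, and the assignment of a random set of potential leaves to each large star. Finishing with an orientation and a matching at each vertex is due to Allen, B\"ottcher, Clemens and Taraz \cite{ABCT}. Our partition of the graph is a variant of that of K\"uhn, Lo, Osthus and Staden \cite{KLOS}, and for paths we use iterative absorption, as in \cite{BKLO}. The main new ingredients are an exact accounting of edges across sparse cuts, a weighting that corrects for the uneven placement of high degree vertices, and completion arguments that need only weak connectivity. We do not use the theory of designs.

\subsection{Notation}

A path in a tree is \emph{bare} if its interior vertices have degree $2$. The neighbour of a leaf is its \emph{parent}. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$, and $a\pm b$ for a number in $[a-b,a+b]$. `Whp' means with probability $1-o(1)$. Rounding is ignored where it does not matter.

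\section{Proof overview and preparation}

We prove both theorems together. If either fails, there is a sequence of counterexamples $(G,T)$ with $n\to\infty$. Here $G$ has vertex set $V$ of size $N\le n/\alpha$, has $nN$ edges and degrees $2n+o(n)$, and is either regular or satisfies the cut condition. Asymptotic notation refers to this sequence, and we pass to subsequences freely.

We first split $G$ into boundedly many well-connected clusters and $o(N)$ exceptional vertices. An error of even one edge in the total demand on a cluster may be impossible to repair, so these totals are controlled exactly.

If $T$ has linearly many leaves, we embed a small skeleton of $T$ in all $N$ copies, putting each of its vertices almost bijectively on $V$. The exceptional vertices switch copies between clusters in the correct proportions. We then embed everything except some leaves, mostly by a hypergraph matching, and orient the unused edges so that they can serve as the missing leaves. This is done differently when the leaves are spread out (Case S) and when they form large stars (Case L). If $T$ has few leaves (Case P), a few copies are used to separate the clusters, and bare paths then push the unused edges into a set of bounded size.

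\subsection{Preliminaries}

We use Chernoff bounds and McDiarmid's inequality (also for random subsets and partitions), with union bounds over polynomially many events. We use Freedman's inequality in this form: a sum of adapted variables in $[0,b]$, whose conditional expectations sum to at most $\mu$, exceeds $2\mu$ with probability at most $2e^{-\mu/6b}$.

The sampling argument in the first lemma is that of Pham, Sah, Sawhney and Simkin \cite{PSSS}.

\begin{lemma}\label{match}
For $\delta,\zeta>0$ there is $C$ such that the following holds for large $t$. Let $\Gamma$ be bipartite, with both sides of size $t$ and minimum degree at least $\delta t$. Suppose $e(I,J)\ge\zeta t^2$ whenever $I,J$ are on opposite sides, $|I|,|J|\ge\delta t/2$ and $|I|+|J|\ge t$. Then $\Gamma$ has a random perfect matching that contains any $j$ given edges with probability at most $(C/t)^j$.
\end{lemma}

\begin{proof}
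Let $1/C'\ll\eta\ll\delta,\zeta$, and let each vertex pick $C'$ of its edges independently at random. If the picked edges contain no perfect matching, then none of them joins some $I$ and $J$ with $|I|+|J|=t+1$ and $s=|I|\le|J|$. For $s\le\eta t$ this has probability at most $2(et/s)^{2s}(s/\delta t)^{C's}$, and these terms have a small sum. For $s>\eta t$ we have $e(I,J)\ge\min(\zeta,\eta\delta/2)t^2$, and a union bound over $4^t$ pairs suffices. So a perfect matching exists with probability at least $1/2$, and we condition on this. Any $j$ disjoint edges are all picked with probability at most $(2C'/\delta t)^j$.
\end{proof}

\begin{theo}[Ehard, Glock and Joos \cite{EGJ}]\label{egj}
Let $\delta\in(0,1)$, $r\ge2$, $\eps=\delta/50r^2$, and let $\Delta$ be large. Let $\mathcal H$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ nonnegative functions $f$ on its edges, each with $\sum f\ge\Delta^{1+\delta}\max f$, there is a matching on which each $f$ has sum $(1\pm\Delta^{-\eps})\sum f/\Delta$.
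\end{theo}

We need a version in which vertices are only available at random. Fix $D,\theta,c>0$. Let $\mathcal H$ be a hypergraph with $n^{O(1)}$ edges, each of size at most $D$, and with edge weights $\omega\ge0$. Each vertex $v$ is \emph{available} with probability $p_v\ge\theta$, and this event depends on at most $D$ members of a family of independent variables. Each variable affects at most $D$ vertices, and distinct vertices of an edge depend on disjoint sets of variables.

A \emph{test} is a function $f:\mathcal H\to[0,D]$ supported on edges of total weight $O(n)$. We allow $f(h)$ to depend on up to $D$ variables other than those of the vertices of $h$, provided each variable affects $f$ only on edges of total weight $O(1)$.

\begin{lemma}\label{nibble}
Suppose the edges containing any vertex $v$ have weight at most $(1+o(1))p_v$, and those containing any two given vertices have weight $O(n^{-c})$. Given $n^{O(1)}$ tests, whp there is a matching $M$ using only available vertices such that every test satisfies
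\[ \textstyle\sum_{h\in M}f(h)=(1+o(1))\sum_h\omega(h)\,\mathbb Ef(h)\pm n^{2/3}.\]
\end{lemma}

\begin{proof}
Let $\omega'(h)=\omega(h)/\prod_{v\in h}p_v$ if all vertices of $h$ are available, and $\omega'(h)=0$ otherwise. Condition on the variables of a vertex $v$. Its $\omega'$-degree then has mean at most $1+o(1)$. The effects of the other variables on it are $O(n^{-c})$ each and sum to $O(1)$. So whp all $\omega'$-degrees are at most $1+o(1)$. In the same way, whp $\sum\omega'f=\sum\omega\,\mathbb Ef\pm n^{0.6}$ for all tests. The $\omega'$-codegrees are $O(n^{-c})$.

Scale $\omega'$ by $1-o(1)$ so that all degrees are at most $1$. Let $\Delta$ be a large power of $n$, replace $h$ by $\lfloor\Delta\omega'(h)\rfloor$ copies, and pad each copy with new vertices to get a simple uniform hypergraph. Add a disjoint dummy part of weight $n^{1/2}$ on which all tests equal $1$. Theorem \ref{egj} now applies for small enough $\delta$.
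\end{proof}

\subsection{Clusters}

\begin{lemma}\label{parts}
There are a constant $k\le1/\alpha$, a partition $V=A_1\cup\dots\cup A_k\cup Z$ and an involution $a\mapsto a'$ of $[k]$ with the following properties.
\begin{enumerate}
\item $|Z|=o(N)$, and each vertex of $A_a$ has $2n-o(n)$ neighbours in $A_{a'}$. In particular $|A_a|=|A_{a'}|+o(N)$.
\item For every $\rho>0$ and all large fixed $j$, a $j$-step random walk on the edges between $A_a$ and $A_{a'}$, from any start, ends at each vertex of the part dictated by parity with probability $(1\pm\rho)/|A_a|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider partitions of $V$ into parts of size $\Omega(N)$, with an involution, such that all but $o(N^2)$ edges join some $A_a$ to $A_{a'}$. The trivial partition is an example. Every part has size at least $2n-o(n)$, so we may take $k$ maximal over all subsequences. Let $\Gamma_a$ be the bipartite graph between disjoint copies of $A_a$ and $A_{a'}$.

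Suppose that, along a subsequence, $\Gamma_a$ has a cut with $o(N^2)$ edges and both sides of size $\Omega(N)$. Let one side be $I\cup J$, with $I\subseteq A_a$ and $J\subseteq A_{a'}$. Counting edges gives $|I|=|J|+o(N)$. If $a\ne a'$, we can refine the partition using the pairs $(I,J)$ and $(A_a\sm I,A_{a'}\sm J)$. If $a=a'$, we pair $I\sm J$ with $J\sm I$, and pair each of $I\cap J$ and $A_a\sm(I\cup J)$ with itself, absorbing sets of size $o(N)$ into other parts. Either way $k$ increases, a contradiction.

Move $o(N)$ vertices to $Z$ so that (i) holds. A set of at most $n$ vertices of $\Gamma_a$ sends about half of its edges or more to its complement, so $\Gamma_a$ has conductance $\Omega(1)$. By Cheeger's inequality the eigenvalues of the walk other than $\pm1$ are bounded away from $\pm1$. All transition probabilities are $O(1/N)$, and (ii) follows.
\end{proof}

We call $V_C=A_a\cup A_{a'}$ the vertex set of a \emph{cluster} $C$. Under the cut condition there is only one cluster. Vertices in $Z$ are \emph{junctions}, and the others are \emph{ordinary}.

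Let $\beta>0$ be a small constant, chosen separately in each case. If a junction $z$ has at least $\beta n$ edges to $A_a$, these edges form an \emph{arm} of $z$. The largest arm, which has at least $n/k$ edges, is the \emph{home} arm, and it determines the home cluster of $z$. An edge is \emph{good} if it joins some $A_a$ to $A_{a'}$ or lies in an arm. Otherwise it is \emph{weak}. There are $o(n)$ weak edges at an ordinary vertex and $O(\beta n)$ at a junction.

Let $G_C$ consist of the good edges meeting $V_C$. Let $C^+$ be $V_C$ together with the junctions whose home is $C$. We write $d(x)$ for the number of good edges at $x$, and $d_C(z)$ for the number in $G_C$. When speaking of degrees, walks and paths, we regard an arm to $A_a$ as a separate vertex, lying in part $a'$. Thus a walk leaves a junction by the arm through which it entered. For injectivity of embeddings, a junction remains a single vertex.

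By Lemma \ref{parts}(ii) there are an even $L\ge4$ and $\gamma>0$, independent of $\beta$, such that any two vertices or arms $x\ne y$ in the same part are joined by
\begin{equation}\label{paths}
\text{at least }\gamma\,d(x)d(y)N^{L-3}\text{ good paths of length $L$ with ordinary interior.}
\end{equation}
We fix $c=1/100L$. By McDiarmid's inequality, (\ref{paths}) is inherited, with the expected loss in the count, by random subgraphs, orientations and vertex subsets of constant density. The same holds for random vertex subsets of density at least $n^{-4c}$. It also survives deleting a subgraph of small enough linear maximum degree. We refer to all this as \emph{inheritance}.

\subsection{Greedy extension}

Let $\Gamma$ be a graph and $U$ a set of at most $t$ ordinary vertices. We say $(\Gamma,U)$ \emph{$\zeta$-links} a set of vertices if any two of them in the same part are joined by at least $\zeta t^{L-1}$ paths of length $L$ in $\Gamma$ with interior in $U$.

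A partial embedding of a forest is \emph{extendable} if its missing edges can be added in steps of two kinds: a pendant edge, or a path of length $L$ between two embedded vertices that necessarily lie in the same part. A missing edge at a junction always has a prescribed arm.

\begin{lemma}\label{greedy}
Let $1/t\ll\eps\ll\zeta,\alpha,1/L$. Let $\phi_w$ be edge-disjoint extendable partial embeddings, and let $\Gamma$ be a graph of unused good edges. For each $w$ let $U_w$ be a set of at most $t$ ordinary vertices not used by $\phi_w$. Suppose $(\Gamma,U_w)$ $\zeta$-links all vertices that can occur as ends of steps for $\phi_w$. Suppose at most $\eps t^2$ edges are missing in total, and at most $\eps t$ at any one vertex of $G$. Then in either of the following situations the embeddings can be completed edge-disjointly, using a subgraph of $\Gamma$ of maximum degree at most $3\sqrt\eps t$.
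\begin{enumerate}
\item Each $\phi_w$ misses at most $\eps t$ edges. The new vertices then lie in $U_w$.
\item We have $t=N$, the forests are subgraphs of $T$, and $\Delta(T)\le\eps N$. All but $\eps N$ of the missing edges of each $\phi_w$ are pendant steps at ordinary vertices. Every ordinary vertex has at least $1.2n$ $\Gamma$-neighbours in a further set $U'_w$ of unused ordinary vertices, disjoint from $U_w$. The new vertices then lie in $U_w\cup U'_w$.
\end{enumerate}
Similarly, suppose a digraph on at most $t$ ordinary vertices of a cluster $\zeta$-links them by directed paths. Then any integer changes of out-degree that sum to zero, and are each at most $\eps t$ in absolute value, can be made by reversing a subgraph of maximum degree at most $3\sqrt\eps t$.
\end{lemma}

\begin{proof}
When a forest vertex is placed, charge its image with the number of edges that were missing at it. Never place a new vertex on a vertex with charge above $\sqrt\eps t$. There are at most $2\sqrt\eps t$ such vertices, and all charges stay below $3\sqrt\eps t$. Avoiding these vertices, the used edges and the vertices of the current copy excludes $O(L\sqrt\eps t^{L-1})$ paths and $O(\sqrt\eps t)$ neighbours, so every step is possible. In (ii), pendant steps at ordinary vertices go to $U'_w$, where the copy has at most $n+1$ vertices, and all other steps go to $U_w$.

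For the last statement, pair each unit of required decrease with a unit of required increase. Join each pair by a directed path of length $L$ or $L+1$ in the same way, and reverse these paths.
\end{proof}

\subsection{Tree partition}

A vertex of $T$ is \emph{big} if its degree is at least $n^{1-c}$. There are at most $2n^c$ big vertices. Passing to a subsequence, we are in one of the following cases, for a constant $\lambda>0$.
\begin{itemize}
\item Case S1: at least $2\lambda n$ vertices are parents of leaves.
\item Case S2: $o(n)$ vertices are parents of leaves, and at least $2\lambda n$ leaves have parents that are not big.
\item Case L: at least $2\lambda n$ leaves have big parents, and there are $o(n)$ other leaves.
\item Case P: there are $o(n)$ leaves.
\end{itemize}
Case S means S1 or S2. Implicit constants below may depend on $\alpha,\gamma,L,\lambda$. The rest of this section concerns Cases S and L.

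Let $H,\Lambda$ be large constants. Choose a set $Y$ of at most $H$ vertices such that the components of $T-Y$ have at most $n/H$ vertices. A \emph{region} is the set of edges meeting one such component, or a single edge inside $Y$.

We will choose a set $S_0$ of \emph{seeds} containing $Y$, the big vertices and a root $u_0$. The smallest subtree containing $S_0$ is a union of fewer than $2|S_0|$ paths, whose interior vertices are not seeds and have degree $2$ in that subtree. From each such path of length greater than $\Lambda$, delete the first and last edge, and call what remains a \emph{link}. The vertices of the subtree not interior to links are \emph{kept}.

The \emph{skeleton} $S$ is obtained from the subtree by replacing each link by a dummy path of length $1$ or $2$, of the same parity. Its vertices are called \emph{roles}, and $|S|\le3\Lambda|S_0|$. Each link lies in one region, to which its dummy path also belongs. No link ends at a big vertex. A \emph{branch} is a component of $T$ minus the kept vertices that has only one kept neighbour, together with the edge to that neighbour.

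Some branches will be declared \emph{free}. For each junction $z$, assign an arm $a_z(\Omega)$ to every region $\Omega$, so that each arm receives a share of the edges outside free branches proportional to its degree, up to an error $O(n/H)$. A greedy assignment does this. Whenever a role is placed at $z$, its edges in $\Omega$ that are not in free branches must use the arm $a_z(\Omega)$.

\subsection{Skeletons}

Let $K\le n^{3c}$. Split each part, and $Z$, uniformly at random into $K$ classes of sizes differing by at most one. For $j\in\mathbb Z_K$ let $V^j$ be the union of the $j$th classes, and write $\tau(x)=j$ for $x\in V^j$. Put
\[ s=1+\big(|Z|+\max_a||A_a|-|A_{a'}||\big)/K=o(N/K).\]
Choose disjoint random sets $X_1,X_2,X_3$, each with $\sqrt{sN/K}$ vertices in every $A_a\cap V^j$. Let $X=X_1\cup X_2\cup X_3$ and $E=X\cup Z$, so $|E|=o(N)$. Vertices outside $E$ are \emph{plain}.

\begin{lemma}\label{skel}
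Let $g\in\{0,1\}$ and $|S|K/N\ll\beta,\gamma$, and give each role $u$ an index $i(u)\in[3]$. Whp there is a random family of edge-disjoint embeddings $\phi_w$, $w\in V$, of $S$ into the good edges, using the prescribed arms, with the following properties.
\begin{enumerate}
\item $\phi_w(u_0)=w$, and all other roles of $\phi_w$ lie in $V^{\tau(w)+g}$.
\item Each role $u$ is placed exactly once on each vertex outside $X_{i(u)}$, at most twice on any vertex, and exactly $|V_C|$ times in each $V_C$.
\item Fix a weighting of the roles with values in $[0,n^{1-c}]$ and total $W\le n$. Whp the roles placed at each vertex have total weight $W+o(n)$.
\item The roles are placed one at a time. Given the past, the probability that $\phi_w(u)=y$ for all $(w,y)$ in a given set is at most $\prod p(w,y)$. Here $p(w,y)=O(K/N)$, except that $p(w,y)=O(K/\beta N)$ if this step starts or ends at a junction.
\end{enumerate}
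\end{lemma}

\begin{proof}
Treat the copies of each class $\tau$ separately, and place the roles outwards from $u_0$. Let $N(u,a)$ be the number of these copies with $u$ in $A_a$. Consider an edge from a role $p$ to its child $u$ in a region $\Omega$. Each junction in $V^{\tau+g}$ is to receive one copy through its arm $a_z(\Omega)$, and a copy with $p$ at a junction leaves through the corresponding arm. So, apart from the step out of the root,
\[N(u,a)=N(p,a')-z_{a'}+z_a,\]
where $z_a$ counts the junctions in $V^{\tau+g}$ whose arm for $\Omega$ goes to $A_a$. Two consecutive steps in one region cancel, and a path from the root changes region at most $2H$ times. Hence $N(u,a)=|A_a\cap V^{\tau+g}|\pm O(Hs)$. Summing over all classes, each cluster sends as many copies to junctions as it receives from them, which gives the last assertion of (ii).

As targets for $u$, take the vertices of $A_a\cap V^{\tau+g}$, and double or omit a uniformly random subset of those in $X_{i(u)}$ to get exactly $N(u,a)$ targets. Any vertex is doubled or omitted with probability $o(1)$, independently for different roles. This gives (iii).

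Fix a random orientation of $G$, and only step along its arcs. Also forbid used edges, steps to a vertex already in the copy, and steps between two doubled vertices. These last three rules exclude $O(|S|)+o(N/K)$ options for any copy or target. First make the $o(N/K)$ steps that involve junctions, each uniformly among its $\Omega(\beta N/K)$ options.

For each part, it remains to find a perfect matching between $t=\Theta(N/K)$ copies and $t$ targets. The graph of allowed steps has degrees $(1\pm\eta)n/K$, with $\eta$ as small as we wish. By inheritance any two copies are joined in it by $\Omega(t^{L-1})$ paths of length $L$. Suppose $I,J$ violate the hypothesis of Lemma \ref{match} for a small constant $\zeta\gg\eta$, with $I$ a set of copies. By near-regularity, their complements $\bar I,\bar J$ satisfy $e(\bar I,\bar J)\le2\zeta t^2$ and $|\bar I|=\Omega(t)$. There are $\Omega(t^{L+1})$ paths of length $L$ from $I$ to $\bar I$. Each uses one of the at most $3\zeta t^2$ edges leaving $I\cup\bar J$, and an edge lies in $O(t^{L-1})$ such paths. This is a contradiction. So Lemma \ref{match} provides the matching and gives (iv).
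\end{proof}

\subsection{Balance}

The dummy edges will be released, and each $\phi_w$ will be extended along good edges to all of $T$ except some leaves. Every edge of every copy, embedded or not, \emph{belongs} to a cluster. Outside free branches this cluster is fixed by the skeleton, and is constant on each region. A free branch belongs to the cluster of the vertex where it is rooted, except that at a junction we may choose the cluster.

For a junction $z$, let $t_C(z)$ count the edges of $T$ that $z$ sends to $C$. These are the edges outside free branches in regions whose arm lies in $C$, and the edges of free branches rooted at $z$ that belong to $C$. Then $\sum_Ct_C(z)=n$. By Lemma \ref{skel}(ii),
\begin{equation}\label{demand}
\textstyle\text{exactly }\ n|V_C|+\sum_zt_C(z)\ \text{ edges of copies belong to }C.
\end{equation}
Let $m(x)$ be the number of missing leaves whose parent is at $x$. Let $m_C(z)$ count those at $z$ that belong to $C$. Let $F$ be the graph of unused edges.

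\begin{lemma}\label{balance}
Suppose some weak edges have prescribed directions, and that for all $C\ne C'$ these make up at most a quarter of the weak edges between $C^+$ and $C'^+$. Then we can orient all weak edges and choose integers $q_C(z)$ so that the following holds. We have $q_C(z)=d_C(z)/2\pm O(\beta n)$ if $C$ is the home of $z$, and $q_C(z)=d_C(z)/2\pm1$ otherwise. Moreover, extend this orientation to $F$ so that each $z$ sends exactly $m_C(z)+q_C(z)-t_C(z)$ good arcs to each $V_C$. Then $d^+_F(z)=m(z)$ for all $z\in Z$, and $\sum_{x\in V_C}(d_F^+(x)-m(x))=0$ for all $C$.
\end{lemma}

\begin{proof}
The edges between different sets $C^+$ fall into bundles: the weak edges between $C^+$ and $C'^+$, and the good edges from a junction to a cluster other than its home. In each bundle, pair up the edges and give the two edges of a pair opposite directions, leaving at most one edge, which has no prescribed direction. If there is more than one cluster then $G$ is regular, so each $C^+$ meets an even number of the remaining edges. Orient these so that each $C^+$ has equal in- and out-degree. Orient the other weak edges arbitrarily, respecting any prescribed directions. Now the edges inside $C^+$ and the arcs leaving it number exactly $n|C^+|$.

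If $C$ is not the home of $z$, let $q_C(z)$ be the number of good arcs from $z$ to $V_C$. Define the home value so that $\sum_Cq_C(z)$ plus the weak out-degree of $z$ equals $n$. This gives the stated estimates, and also $d^+_F(z)=m(z)$. If $b_C$ is the number of weak arcs with tail in $V_C$, the count above rearranges to
\[\textstyle e(G_C)+b_C=n|V_C|+\sum_zq_C(z).\]
Let $e_C$ be the number of used edges of $G_C$. Then
\[\textstyle\sum_{x\in V_C}d^+_F(x)=e(G_C)-e_C+b_C-\sum_z(m_C(z)+q_C(z)-t_C(z)).\]
By (\ref{demand}), $\sum_{x\in V_C}m(x)=n|V_C|+\sum_zt_C(z)-e_C-\sum_zm_C(z)$. These two quantities are equal.
\end{proof}

\section{Approximate decomposition}\label{approx}

This section deals with Case S. Choose constants
\[ 1/L_1,\,1/H,\,1/\Lambda\ll\rho\ll\theta_0\ll\beta\ll\rho'\ll\eps\ll\eps'\ll\theta\ll\lambda,\gamma,\alpha,1/L .\]
In Case S1 choose also $1/D_0\ll1/K\ll1/D_1$, smaller than all of these. We require that the components of the forests $T-v$, for big $v$, whose order lies in $(D_1,D_0]$ have at most $\rho n$ vertices in total. This is possible by the pigeonhole principle, applied to a rapidly increasing sequence of $1/\rho+2$ values. In Case S2 let $K=D_1=1$, and let $1/D_0$ be much smaller than all other constants.

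\subsection{Pieces}

Include among the seeds at most $n/D_0$ vertices whose removal leaves components of order at most $D_0$. In Case S2 include all parents of leaves too, so that every branch is a single leaf. Then $\sigma=|S|/n=O(\Lambda/D_0)$. We write $O^*(\cdot)$ when the implicit constant may depend on all constants except $D_0$. All branches are free. Embed the skeletons by Lemma \ref{skel} with $g=0$.

In each link choose a subpath of length $L$, called its \emph{window}, with the fewest vertices in or hanging from its interior. These vertices number at most $2Ln/\Lambda$ over all links. Removing them splits the component containing the link into at most two trees, each attached by one edge to a kept vertex. These trees and the branches are the \emph{pieces}. Each piece is rooted at a role, has one \emph{first edge} at that role, and has at most $D_0$ edges. It is \emph{big} if its role is big. Big pieces are branches. Discard those with more than $D_1$ edges.

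Reserve $\eps n$ leaves in the remaining pieces. In Case S1 their parents are to be distinct and not kept. In Case S2 their parents are to be neither big nor $u_0$. The \emph{type} of a piece is its isomorphism type as a rooted tree with reserved leaves marked. A \emph{group} consists of the big pieces with a given role and type. Discard the groups with fewer than $n^{1-2c}$ pieces. If fewer than $\rho n/D_1$ big pieces remain, discard these too.

Let $m=(\eps-O(\rho))n$ be the number of surviving reserved leaves. Let $n_1$ be the number of pieces, $n_B$ the number of big pieces, and $n_2$ the number of edges of pieces that are not first edges. Then
\[ n_1+n_2=(1-O(\rho))n,\qquad n_B\le(1-\lambda)n .\]

\subsection{Weights}

Big pieces need special care, since a big vertex can place a linear number of them and so cause large codegrees. We decide in advance which group may use each vertex. Represent each group $J$, with $n_J$ pieces, by an arc of length $n_J/n_B$ in $\mathbb R/\mathbb Z$. The arcs partition the circle, with groups of equal type consecutive. For each $y\in V$ choose $\xi_y\in\mathbb R/\mathbb Z$ independently and uniformly. For $j\in\mathbb Z_K$ let $\chi_j(y)$ be the group containing $\xi_y+j/K$.

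Edges inside $E$ are ignored until Section \ref{small}. For a good edge $xy$ with $x\in X$, let $\nu(x,y)\in\{0,1,2\}$ be the number of times the role of $\chi_{\tau(x)}(y)$ is placed at $x$. Set
\[ r(xy)=1+\frac{(1-\nu(x,y))\,n_B}{2n-n_1}\in[\lambda,2-\lambda].\]
Set $r=1$ on other good edges, and everywhere if $n_B=0$. Let $Q$ be the random walk on good edges with weights $r$. Put $\pi(x)=\sum_yr(xy)/2n$ for each vertex or arm $x$.

We define \emph{ideal weights} on the homomorphic images of a piece of the copy $w$, rooted at $x$. All edges but the first are steps of $Q$. If $x$ is plain then so is the first edge. If $x\in E$, the first edge is uniform among the good edges at $x$, or among those of the prescribed arm if the piece is not a branch. For a piece in a group $J$, we then multiply the weight of the first edge $xy$ by $n_B/n_J$ if $\chi_{\tau(w)}(y)=J$, and by $0$ otherwise. Whp every piece has total weight $1+o(1)$.

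The \emph{load} of an edge of $G$ is the total weight with which it is used. A \emph{slot} is a pair $(w,y)$, and its load is the total weight with which the copy $w$ uses $y$.

\begin{lemma}\label{ideal}
Whp the ideal weights have the following properties.
\begin{enumerate}
\item Each good edge not inside $E$ has load $1\pm O(\beta)$.
\item In each direction, such an edge has load between $\lambda\eps/3$ and $2\eps$ from reserved leaves.
\item Each slot has load at most $1-\lambda/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every role is placed once at each plain vertex, and $|E|=o(N)$. So if there are $n_t$ non-big pieces of a given type, their first edges end at a vertex or arm $y$ with total weight $n_t\pi(y)+o(n)$.

For big pieces of a given type, the proportion of $j$ for which $\chi_j(y)$ has that type is $n_t/n_B\pm2/K$, and it is exact in Case S2. The $r$-weight at $y$ is equally divided among the classes, up to $o(n)$. So the same estimate holds, with an additional error $O(n\pi(y)/K)$ in Case S1. This is negligible as $K\gg D_1$.

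Since $\pi$ is stationary for $Q$, these estimates persist at every depth. Hence the edges that are not first edges put load $r(xy)n_2/2n\pm\rho$ on each direction of $xy$. First edges from a plain $x$ put load $r(xy)n_1/2n+o(1)$ on $xy$. First edges from a junction put load $n_1/2n\pm O(\beta)$ on each of its good edges, since only $O(|S|)$ pieces are not branches. By Lemma \ref{skel}(iii), first edges from $x\in X$ put load
\[ \frac{n_1+(\nu(x,y)-1)n_B}{2n}+o(1)=1-r(xy)\frac{2n-n_1}{2n}+o(1)\]
on $xy$. As $n_1+2n_2=2n-n_1-O(\rho n)$, (i) follows in all cases. The same calculation for reserved leaves gives (ii).

For (iii), a step from a plain vertex reaches $y$ with probability at most $(2-\lambda+o(1))/2n$. For the first step from a root in $E$ the bound is $(1+O(\beta))/2n$, apart from the $O(|S|)$ pieces that are not branches. Other steps start in $E$ with probability $o(1)$. Only one group of a copy can use $y$ as the end of a first edge, and it behaves there like $n_B$ pieces without the multiplier. So the load is at most $(1+O(\beta))(2-\lambda)/2$.
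\end{proof}

A piece must avoid $\phi_w(S)$ and the edges used by skeletons. Call a step that fails to do so \emph{illegal}. We cannot just delete the images with an illegal step, because $D_0\sigma$ is not small. Instead we delete images with an illegal first edge, and condition each later step on being legal. We then delete the non-injective images, which have weight $o(1)$. Call the resulting weights $\omega$.

\begin{lemma}\label{real}
Whp the following hold when passing from ideal weights to $\omega$.
\begin{enumerate}
\item The weight of each placement of an edge of a piece increases by a factor of at most $1+4\rho$.
\item At each vertex or arm $v$, the total load of edges decreases by $O(\rho d(v))$. So does the weight of parents of reserved leaves at $v$.
\item The total weight of the pieces of any one copy, or of those rooted at any one vertex, counted with their sizes, decreases by at most $\rho n$.
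\end{enumerate}
\end{lemma}

\begin{proof}
A step is illegal with probability $O^*(\sigma)$, so conditioning multiplies each transition probability by $1+O^*(\sigma)$. For big pieces the same bound on illegal first edges holds on average over a copy, and, by Chernoff bounds for the $\xi_y$, on average over a root vertex. This gives (iii), and gives (i) up to depth $L_1+1$.

By Lemma \ref{parts}(ii) and $|E|=o(N)$, after $L_1$ steps from any start $Q$ is at $y$ with probability $(1\pm\rho)\pi(y)/|A_a|$, where $a$ is the appropriate part. So at greater depth only the last $L_1+1$ steps matter, and (i) follows. For the same reason, in (ii) we lose a proportion $O(\rho)$, together with the weight of walks through $v$ that have an illegal step among their last $L_1+1$ steps.

To bound this last loss, note that at most $2|S|$ copies contain $v$ in their skeleton, and $O(|S|)$ skeleton edges meet $v$. Each of these accounts for load $O^*(1)$ at $v$. Every other illegal step involves a further vertex of the walk, which has $O(|S|)$ bad values out of $\Omega(\beta n)$. The loss is therefore $O^*(\sigma)n$.
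\end{proof}

\subsection{Hypergraph matching}

Give each good edge not inside $E$ one of the following labels, independently.
\begin{itemize}
\item It is a \emph{hub edge for $w$}, in a given direction, with probability equal to its ideal load from first edges of big pieces of $w$ in that direction.
\item It is an arc of the \emph{reserve} $R$, in a given direction, with probability $1-\rho'$ times its ideal load from reserved leaves in that direction.
\item It is \emph{spare} with probability $\theta_0$, and otherwise it is \emph{common}.
\end{itemize}
By Lemmas \ref{ideal} and \ref{real}, and since $\beta\ll\rho'\eps$, this is well defined. Moreover the probability of being common exceeds the $\omega$-load from edges that are neither reserved leaves nor first edges of big pieces. Labels of skeleton edges are ignored.

Only one edge can be a hub edge for $w$ directed to $y$, namely the edge from the image of the role of $\chi_{\tau(w)}(y)$. If it is, the slot $(w,y)$ is \emph{owned}. Using a further independent variable, declare an unowned slot \emph{listed}, \emph{spare} or \emph{common}, so that it is listed with overall probability $\theta$ and spare with overall probability $\theta_0$. By Lemma \ref{ideal}(iii), the probability of being common exceeds the load of the slot from vertices that are not ends of big first edges.

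Delete the reserved leaves from the pieces. For each image of a piece of $w$, form a hyperedge of weight $\omega$. It contains a vertex standing for that piece of $w$, and the edges and slots used by the image, all of which are required to be common. The exception is the first edge of a big piece. This is required to be a hub edge for $w$, and its slot is omitted from the hyperedge.

The hypotheses of Lemma \ref{nibble} hold. Indeed, the edge on which a slot of $w$ depends is never in a hyperedge containing that slot. Any two vertices of a hyperedge have codegree $O(n^{-c})$. The largest codegree is between the first edge of a non-big piece and the slot at its end, and a non-big role has fewer than $n^{1-c}$ pieces.

We use tests that count, with their sizes, the embedded pieces of each copy and those rooted at each vertex or arm. Further tests count the used edges, the parents of reserved leaves and the ends of windows at each vertex or arm. In Case S1 we also use two random tests:
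\begin{itemize}
\item for $x,y\in V$, the number of copies $w$ with the parent of a reserved leaf at $x$ and with $(w,y)$ listed;
\item for $w$ and $y\notin\phi_w(S)$, the number of parents of reserved leaves of $w$ that are adjacent to $y$ in $R$.
\end{itemize}
In these two we ignore the images containing $y$, which contribute $o(n)$.

A matching from Lemma \ref{nibble} extends the embeddings injectively and edge-disjointly. What remains, apart from reserved leaves, consists of the discarded and unmatched pieces, and the windows with the trees hanging from them. These have $O(\rho n)$ edges in each copy, and $O(\rho n)$ edges at each vertex of $G$. The embeddings are extendable, as each dummy path has the parity of its link. By inheritance, Lemma \ref{greedy}(i) embeds these parts using spare edges and spare slots. A free branch at a junction uses the home arm in this step, and reserved leaves in unmatched pieces are embedded with their pieces.

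Only reserved leaves are now missing. In Case S2, distribute the missing leaves at each junction among its arms in proportion to their degrees. The tests and Lemmas \ref{ideal} and \ref{real} give the following.

\begin{lemma}\label{left}
At each ordinary vertex or arm $v$, the good edges of $F$ and the edges of $R$ differ in $O(\rho'\eps\,d(v))$ edges, and $m(v)=d^+_R(v)\pm O(\rho'\eps\,d(v))$. Also $t_C(z)=(1\pm O(\beta))d_C(z)/2$ for all junctions $z$ and clusters $C$. No embedded piece uses a listed slot.\qed
\end{lemma}

\section{Exact decomposition}

\subsection{Small stars}\label{small}

We continue with Case S. Orient the weak edges by Lemma \ref{balance}, the edges of $R$ as in $R$, and the rest of $F$ arbitrarily. Each junction $z$ has $\Omega(\eps d_C(z))$ arcs of $R$ to and from $V_C$. By Lemma \ref{left}, we can reverse $O(\rho'\eps d_C(z))$ of them to meet the condition of Lemma \ref{balance}.

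The errors $d_F^+(x)-m(x)$ at ordinary vertices are now $O(\rho'n)$ and sum to zero on each cluster. By Lemma \ref{ideal}(ii) and inheritance, the last part of Lemma \ref{greedy} corrects them. Thus $d^+_F(x)=m(x)$ for all $x\in V$, and $F$ differs from $R$ in $O(\sqrt{\rho'}n)$ arcs at each vertex. In particular $m(x)=\Theta(m)$, the underlying graph of $F$ has degrees $O(m)$, and its codegrees are $O(\eps m)$.

It remains to match the missing leaves at each $x$ with the arcs leaving $x$, so that no copy uses a vertex twice. Let $m_w(x)\le n^{1-c}$ be the number of missing leaves of $w$ at $x$. Call $w$ \emph{heavy} for a set $U$ if $\sum_{x\in U}m_w(x)>\eps'm$.

\begin{lemma}\label{light}
We may assume the following for all $x,y\in V$.
\begin{enumerate}
\item At most $\eps'm$ missing leaves at $x$ belong to copies with $y\in\phi_w(S)$.
\item Every nonempty $U\subseteq N_F(y)$ has a vertex at which at most $\eps'm$ missing leaves belong to copies that are heavy for $U$ and have $y\notin\phi_w(S)$.
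\end{enumerate}
\end{lemma}

\begin{proof}
In Case S1 we have $m_w(x)\le1$, so (i) holds as $y$ lies in at most $2|S|$ skeletons. By our last test, a copy with $y\notin\phi_w(S)$ has $O(\eps m)$ parents of missing leaves in $N_F(y)$. So no such copy is heavy, and (ii) holds.

In Case S2 both statements follow from Lemma \ref{skel}(iv), where $K=1$. Let $\mu_u\le n^{1-c}$ be the number of reserved leaves at the role $u$. Placing $u$ can increase the count in (i) in two ways: a copy containing $y$ arrives at $x$, or a copy with leaves at $x$ arrives at $y$. The increase is at most $4n^{1-c}$, and its conditional mean is $O^*(\mu_u|S|/N+m/N)$. These means sum to $O^*(\sigma m)$, so Freedman's inequality gives (i).

For (ii), fix a set $U$ of vertices and a set $W$ of copies, each of size at most $t$, where $t=O(\eps N/\eps')$. Put $\Sigma=\sum_{w\in W,x\in U}m_w(x)$. For each role, at most $2|Z|t$ of the pairs in $W\times U$ involve a junction in the sense of Lemma \ref{skel}(iv). So their bounds $p(w,x)$ sum to $O(\eps t/\eps')+o(t)$. Using $e^v-1\le2v$ on $[0,1]$ and conditioning role by role,
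\[\mathbb E\exp(n^{c-1}\Sigma)\le\exp\big(O(\eps/\eps')\,n^{c-1}mt\big).\]
Thus $\Sigma>\eps'^3mt$ has probability $\exp(-\Omega(\eps'^3\eps n^ct))$, which allows a union bound over all $U,W$. Now let $U\subseteq N_F(y)$ and let $W$ be the set of copies heavy for $U$. We may take $t=O(|U|/\eps')$, so $\Sigma\le\eps'm|U|$, and (ii) follows by averaging.
\end{proof}

For each $y$, use (ii) repeatedly to order $N_F(y)$ as $x_1,x_2,\dots$, with $x_i$ chosen from $U_i=\{x_i,x_{i+1},\dots\}$. Say that $w$ is \emph{permitted} on $x_iy$ if $y\notin\phi_w(S)$ and $w$ is not heavy for $U_i$. Considering the first $i$ for which $w$ is permitted, we get
\begin{equation}\label{perm}
\textstyle\sum\{m_w(x): w\text{ is permitted on }xy\}\le\eps'm\quad\text{for all }w,y.
\end{equation}
Each arc leaving $x$ fails to permit at most $2\eps'm$ of the missing leaves at $x$. Conversely, fix $w$ and $x$. The codegree bound gives $\sum_{y\in N_F(x)}\sum_{x'\in N_F(y)}m_w(x')=O(\eps m^2)$. So $w$ fails to be permitted on at most $|S|+O(\eps m/\eps')\le\eps'm$ arcs leaving $x$.

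Let $\Gamma_x$ join a missing leaf of $w$ at $x$ to the arc $xy$ whenever $(w,y)$ is listed. Whp it has minimum degree at least $\theta m(x)/3$. For leaves this is McDiarmid's inequality, applied to $N^+_R(x)$. For arcs it follows from our first random test in Case S1, and from McDiarmid's inequality in Case S2.

Also $\Gamma_x$ has density at least $\theta/2$ between any two sets of size at least $\theta m(x)/10$. Indeed, for a given set of leaves and a given set of vertices this fails with probability $\exp(-\Omega(n^{1+c}))$, with a constant depending on $\theta$ and $\eps$. We take a union bound over $e^{O(N)}$ choices. In Case S1 a set of leaves at $x$ is just a set of copies, and in Case S2 the leaves at $x$ were fixed before the labels were chosen.

Process the vertices $x$ in any order. Delete from $\Gamma_x$ the pairs that are not permitted, and those where $y$ has already been used for a leaf of $w$. As long as the deleted graph has maximum degree at most $\sqrt{\eps'}m$, Lemma \ref{match} gives a random perfect matching that uses each pair with probability at most $C/m$, where $C$ depends on $\theta$ but not on $\eps'$ or $\eps$. Embed the leaves at $x$ accordingly.

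Consider the deletions of the second kind at a later vertex $x$. For an arc $xy$, their conditional means sum to at most $\sum_wm_w(x)\cdot\eps'm\cdot C/m=O(C\eps'm)$, by (\ref{perm}). For a leaf they sum to $O(C\eps m)$, by the codegree bound. Each earlier vertex contributes at most $n^{1-c}$ to either count. By Freedman's inequality, whp the process never stops. It embeds all missing leaves and uses all of $F$, which completes Case S.

\subsection{Large stars}

In Case L choose constants
\[1/H,\,1/\Lambda,\,1/\ell\ll\theta_0\ll\rho\ll\beta\ll\theta_1\ll\theta_2\ll\lambda,\gamma,\alpha,1/L.\]
Let $P$ be the set of big vertices with at least $n^{1-2c}$ leaves. Let $\mu_p$ be the number of leaves at $p\in P$, and put $\mu=\sum\mu_p=\eta n$, so $\eta\ge\lambda$. These leaves are the free branches, and they will be embedded last. The tree $T^\circ$ obtained by deleting them has $o(n)$ leaves.

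Let $u_0\in P$ have the most leaves, and take only the compulsory seeds, so that $|S|=O(\Lambda n^c)$. Put $K=n^{2c}$. Then $N/K=o(\mu_{u_0})$.

If $\mu_{u_0}\ge\mu/10$, let $P_1=P_2=P_3=\{u_0\}$. Otherwise partition $P$ into $P_1,P_2,P_3$, each carrying at least $\mu/5$ leaves, and give the roles in $P_{i+1}$ index $i$ (mod $3$). Apply Lemma \ref{skel} with $g=1$. A \emph{node} at $x$ is a pair $(w,p)$ with $p\in P$ and $\phi_w(p)=x$. Its \emph{demand} is $\mu_p$.

Give each $y\in V$ an independent label $\chi(y)\in P$, with probabilities proportional to $\mu_p$. If $y\in X_i$, choose it from $P_i$ only. Whp the labels are distributed as expected, up to $n^{2/3}$, on the polynomially many vertex sets considered below. Let $\nu(x,y)$ be the number of nodes at $x$ with role $\chi(y)$. It equals $1$ unless $x\in X$.

\step{Holding slots.} An edge is \emph{near} if the classes of its ends differ by at most $2$, and \emph{far} otherwise. We will orient every edge not used by the kept part of a skeleton. Each arc $xy$ will be assigned to a node $(w,p)$ at $x$, and will \emph{hold} the slot $(w,y)$.

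A near edge is directed as $xy$ with $\tau(y)-\tau(x)\in\{0,-1,2\}$, and is assigned to $(x,u_0)$. A far edge may be directed as $xy$ if $\nu(x,y)\ge1$. It is then assigned to a node at $x$ with role $\chi(y)$, chosen at random if there are two.

Every far edge has a possible direction. This is clear unless $x\in X_i$ and $y\in X_j$. In that case $\nu(x,y)=0$ forces $j=i+1$, and $\nu(y,x)=0$ forces $i=j+1$, and these cannot both hold.

The skeleton of $w$ has its root in class $\tau(w)$ and its other roles in class $\tau(w)+1$. So a held slot $(w,y)$ never has $y\in\phi_w(S)$. No slot is held twice. Indeed, a far arc holding $(w,y)$ must start at $\phi_w(\chi(y))$. If a near arc holds $(w,y)$, then $\tau(y)$ is within $2$ of both $\tau(w)$ and $\tau(w)+1$, so no far arc holds it.

Prescribe a possible direction for each edge that is near or lies inside $E$, and for each weak edge meeting $X$. Weak edges between two junctions are exempt unless they are near. A given weak edge is prescribed with probability $o(1)$, over the choice of the classes and of $X$. So by Markov's inequality, whp Lemma \ref{balance} applies, and we use it to orient the weak edges.

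Each remaining edge is good and far, and has a plain end $y$. Direct it from $x$ to $y$ with probability $1/2$ if $x$ is plain, and with probability $\nu(x,y)\eta/2$ if $x\in E$. Otherwise direct it from $y$ to $x$. Independently, give it at most one mark:
\begin{itemize}
\item \emph{spare}, with probability $\theta_0$;
\item \emph{flexible}, with probability $\theta_1$, provided $\nu(x,y)=1$;
\item \emph{common}, with probability $1-\eta+\rho$, provided both ends are plain.
\end{itemize}
A flexible edge holds its slots in both directions.

Finally, consider a slot $(w,y)$ with $y$ plain that is not held. Independently, it is \emph{offered} to the node $(w,p)$ with probability $\theta_2\mu_p/\mu$, for each $p\in P$. It is \emph{spare} with probability $\theta_0$, and otherwise it is \emph{common}.

\step{Embedding $T^\circ$.} Say that $y$ is \emph{excluded} for $w$ if $y\in E$, or $\tau(y)$ is within $3$ of $\tau(w)$, or $\phi_w(\chi(y))y$ is a weak edge. If $y$ is not excluded, then $(w,y)$ is common with probability at least $1/2-2\theta_2$. Each copy excludes $O(\beta n)$ vertices. All but $o(N)$ copies exclude only $o(n)$, since on average only $o(n)$ of the leaves of a copy have parents at junctions. Each plain vertex is excluded by $o(N)$ copies.

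In $T^\circ$ choose bare paths of length $\ell$, at distance at least $3L$ from one another and from the kept vertices, that cover all but $O(n/\ell)$ edges. The skeleton determines the part in which each such path must start. Weight its images by a random walk on the far good edges between non-excluded vertices, started uniformly in that part.

Each far good edge with plain ends then has load $1-\eta-O(1/\ell)+o(1)$. Each slot has load at most $(1+O(\beta))(1-\eta)/2$, and codegrees are $O(1/n)$. So Lemma \ref{nibble} embeds all but $o(n)$ of these paths in each copy, on common edges and slots. Using tests, we also ensure two things for all $x$ and $p$. At most $O(\rho\mu_p)$ common edges $xy$ with $\chi(y)=p$ stay unused, and $O(n/\ell)$ paths end at $x$.

Lemma \ref{greedy}(i) embeds the rest of $T^\circ$ on spare edges and slots. It applies because, working outwards from $u_0$, each embedded path or lower end of a link is reached by its own missing path of length $L$.

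\step{Embedding the leaves.} Now $F$ is oriented, and each arc holds an unused slot. A node with role $p$ has been assigned $(1\pm O(\beta))\mu_p$ arcs. To see this, note that $x$ has $(2\pm O(\beta))n\mu_p/\mu$ far good edges to plain vertices with label $p$. Each node with role $p$ at $x$ receives a proportion $\eta/2\pm O(\rho)$ of these, by the choice of probabilities. Weak edges add $O(\beta\mu_p)$ arcs, and edges to $E$ add $o(\mu_p)$. Near edges add $O(N/K)=o(\mu_{u_0})$ arcs, and only to root nodes.

A junction $z$ sends $(\eta/2\pm O(\beta))d_C(z)$ good arcs to $V_C$. The number required by Lemma \ref{balance} satisfies the same estimate, because $t_C(z)-m_C(z)=(1-\eta)nd_C(z)/d(z)\pm O(n/H)$. So we can meet that requirement by reversing flexible arcs at $z$.

At every ordinary vertex, a constant proportion of the edges can be flexible in either direction. For $x\in X$ this holds because the roles placed exactly once at $x$ carry at least $\mu/10$ leaves. By inheritance and Lemma \ref{greedy}, reversing further flexible arcs gives $d_F^+(x)=m(x)$ for all $x$.

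Fix $x$, and let its nodes $i$ have demands $\mu_i$ and excesses $\delta_i$. Then $\sum\delta_i=0$. Also $|\delta_i|=O(\theta_1\mu_i)$, since that bounds the number of flexible edges that can be assigned to $i$. An unmarked arc $xy$ assigned to $i$ can be moved to a node $j=(w,p)$ at $x$ if $(w,y)$ is offered to $j$. Whp, for all $i\ne j$, there are $\Omega(\theta_2\mu_i\mu_j/\mu)$ such arcs that can be moved to $j$ and to no other node. This follows from McDiarmid's inequality, as $\mu_i\mu_j/\mu\ge n^{1-4c}$.

Sending $(\delta_i\mu_j-\delta_j\mu_i)/m(x)=O(\theta_1\mu_i\mu_j/\mu)$ units from $i$ to $j$, for every pair, cancels all excesses. By integrality of flows, we can therefore move arcs so that every node receives exactly its demand. Offered slots are unused and not held, and each is offered to only one node. So the arcs assigned to the nodes embed all remaining leaves injectively. This completes Case L.

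\subsection{Paths}

In Case P we have $\Delta(T)=o(n)$. For any fixed $\ell$, all but $o(n)$ edges of $T$ lie in bare paths longer than $\ell$. Choose constants
\[ \frac1{\ell_0}\ll\theta_0\ll\rho_0\ll\sigma_0\ll\kappa_1,\frac1{m_0}\ll\frac1M\ll\frac1\ell\ll\sigma\ll\rho\ll\kappa\ll\beta\ll\eps\ll\gamma,\alpha,\frac1L.\]
In applications of Lemma \ref{greedy}(ii), $U_w$ is a random tenth of the ordinary vertices allowed for the copy, and $U'_w$ consists of the others.

\begin{lemma}\label{sep}
There are edge-disjoint copies of $T$ that cover all weak edges and leave a multiple of $n$ edges in each $G_C$. They use $O(\sqrt\eps n)$ edges at each ordinary vertex and home arm, and $o(n)$ edges of each other arm.
\end{lemma}

\begin{proof}
A copy \emph{crosses} an edge $xy$ if an edge of a bare path is mapped to $xy$, and the copy continues on the two sides in the clusters of $x$ and $y$. At a junction it continues through the home arm. Fix a bare path of $T$ with $\ell_n+1$ edges, where $\ell_n\to\infty$, and put $b=\lceil n/\ell_n\rceil=o(n)$. Join two clusters if there are at least $2b$ edges between $C^+$ and $C'^+$. Call the components of this graph \emph{families}. For each edge of a spanning forest of it, set aside $2b$ corresponding edges of $G$.

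There are $o(n)$ edges between different families, and they are all weak. Each family meets an even number of them, so we can orient them with equal in- and out-degree at each family. Cover each by its own copy, crossing at one fixed edge of $T$ in the given direction. Suppose a family has $v$ vertices and out-degree $j$. It contains $nv-j$ edges, of which these copies use $j(n-1)$. So a multiple of $n$ edges remain in it.

Split the other weak edges, apart from those set aside, into $O(\beta n)$ matchings of size at most $\eps^2n$. Each matching should run between one pair $C^+,C'^+$, possibly with $C=C'$. One copy can cross all edges of such a matching. Working outwards from a root, use well separated bare paths, and cross the next edge in whichever direction starts in the current cluster. Shifting the crossing by one place if necessary gives the parity needed for extendability.

Now treat the edges $C'C$ of the spanning forest from its leaves inwards, where $C'$ is the child. Cover the $2b$ edges set aside by $b$ pairs of copies. In a pair, one copy crosses into $C'$ with $s$ edges beyond the crossing, and the other crosses out of $C'$ with $s'$ edges beyond it. Together they use $s-s'-1$ edges of $G_{C'}$, modulo $n$. The fixed bare path allows any value $s-s'\in[0,\ell_n]$. So we can make the number of remaining edges of $G_{C'}$ divisible by $n$. The last cluster of each family is then automatically correct.

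All these copies are embedded by Lemma \ref{greedy}(ii). Only home arms are involved in this step, so the linking constant does not depend on $\beta$.
\end{proof}

Fix a cluster, and let $G'$ be what remains of $G_C$. It suffices to decompose $G'$. Its ordinary degrees are at least $1.9n$, its arms have degree at least $\beta n/2$, and it satisfies (\ref{paths}) with $\gamma/2$.

\step{The vortex.} Let $U_0$ consist of the ordinary vertices and arms of the cluster. Choose random nested sets $U_1\supset\dots\supset U_t$ of ordinary vertices, with $|U_1|=\kappa_1N$, $|U_{i+1}|=\kappa|U_i|$ and $m_0\le|U_t|\le m_0/\kappa$. Put $U_{t+1}=\emptyset$. With positive probability, the following hold for all $i\in[t]$ and some $\zeta=\Omega(1)$.
\begin{enumerate}
\item $(G'[U_i],U_i\sm U_{i+1})$ $\zeta$-links $U_i$, at scale $|U_i|$. Some orientation of $G'[U_t]$ does so by directed paths.
\item Each $y\in U_{i-1}$ has at least $\zeta\beta|U_i|$ neighbours in $U_i$. It also has at least $\zeta\beta N$ common ordinary neighbours outside $U_1$ with each of at least $\zeta\beta|U_i|$ vertices of $U_i$.
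\end{enumerate}
Indeed, the corresponding statements hold in the whole cluster, and level $i$ involves $O(|U_{i-1}|^2)$ conditions, each failing with probability exponentially small in $|U_i|$. Put $e_i=e(G'[U_i])$.

For each $i<t$ and $y\in U_i\sm U_{i+1}$, choose a \emph{switch}. This is a path $yxy^+$ with $y^+\in U_{i+1}$ and with $x$ ordinary and outside $U_1$. By (ii), we can choose the switches edge-disjoint, with each vertex in boundedly many of them. Let $R_0$ contain each other edge between $U_1$ and its complement with probability $\sigma_0$.

\step{Absorbers.} A \emph{request} of level $i$ is a bare path of a copy whose ends are embedded in $U_{i+1}$ and whose interior is missing. It is \emph{long} if it has length $\ell$, and \emph{short} if it has length $\ell'=2L+10$. We prepare the following copies, called absorbers.
\begin{itemize}
\item For level $0$, there are $\eps N$ copies with short requests. Each avoids its own random set $W_w$ of density $1/10$, except for ends of requests.
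\item For each level $1\le i<t$, there are $M|U_i|$ copies. Together they have $2\sigma|U_i||U_{i+1}|$ short requests, and all their other requests are long.
\item There are $(1-\rho)e_t$ copies that each miss one leaf, with its parent in $U_t$. The number of these parents at $v$ is within $2\rho|U_t|$ of the out-degree of $v$ in the orientation from (i).
\end{itemize}
Let $b_i$ be the number of edges missing from the requests of level at least $i$ and from these leaves. Choose the numbers of requests so that, up to rounding,
\[b_i=(1-\rho)e_i\quad(1\le i\le t),\qquad b_0=e_1+|R_0|+\rho_0N^2.\]
Spread the requests of each kind evenly over the copies of their level, on well separated bare paths. Spread their ends evenly over the vertices of $U_{i+1}$ in the parts dictated by parity. By Lemma \ref{greedy}(ii), the absorbers can be embedded so that all their other vertices lie outside $U_1$, and so that they avoid $R_0$ and the switches.

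\step{The bulk.} The remaining number of copies, $e(G')/n$ minus the number of absorbers, is at least $0.9|V_C|$. Let $p_1,p_2$ be the parents of the two ends of a longest path in $T$. If the cluster has two parts, put $p_1$ in each part for half of the remaining copies.

Assign each switch $yxy^+$ its own occurrence of $p_1$ or $p_2$ in the part of $x$, and embed that vertex at $x$. There are enough occurrences, and we may keep two switches of one copy disjoint. The copy must avoid $y$ and $y^+$, and one of its leaves at $x$ is postponed.

Let $G''$ consist of the unused edges outside $G'[U_1]$, $R_0$ and the switches. In each of these copies choose bare paths of length $\ell_0$, at distance at least $3L$ from one another and from $p_1,p_2$, that cover all but $O(n/\ell_0)$ edges. Weight their images by the stationary random walk on $G''$, started in the required part. All edges then have the same load. By the choice of $b_0$, it lies between $1-O(\rho_0)$ and $1-\rho_0$. Each slot has load at most $0.7$.

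Declare each edge and slot spare with probability $\theta_0$. As in Case L, embed almost all of these paths on the other edges and slots by Lemma \ref{nibble}, and embed the rest of the copies by Lemma \ref{greedy}(i). Using tests, we leave $O(\rho_0N)$ edges of $G''$ at each vertex.

Now resolve the switches, for $y$ in $U_0\sm U_1$, $U_1\sm U_2,\dots$ in turn, by sending the postponed leaf to $y$ or to $y^+$. Either choice uses one edge at $x$. So we can ensure that, at every vertex or arm outside $U_t$, the unused degree has the parity of the number of request ends there. Exactly $b_0$ edges are unused, and they include $G'[U_1]$ and $R_0$.

\step{Covering down.} We fill the requests level by level, preserving this parity condition. Just before level $i\ge1$, the $b_i$ unused edges will form a subgraph of $G'[U_i]$ that contains $G'[U_{i+1}]$ and misses $O(\sqrt\rho|U_i|)$ edges at each vertex.

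At level $i$ we first split the unused edges outside $G'[U_{i+1}]$ into paths with both ends in $U_{i+1}$, called \emph{items}. For $i=0$, start with the unused edges outside $R_0\cup G'[U_1]$, each as a path of length one.

For $i\ge1$, let $R_i$ contain each unused edge between $U_i\sm U_{i+1}$ and $U_{i+1}$ with probability $\sigma$. Decompose the other edges to be covered into paths, with each vertex an end of at most two. This is possible by Lov\'asz's theorem \cite{Lov} that a graph with all degrees odd has a path decomposition with each vertex an end of exactly one path: first add a pendant edge at each vertex of even degree. Cut each path into segments of length $\ell-\ell'$ at a random offset, allowing shorter segments at its two ends. With positive probability, each vertex is an end of $O(|U_i|/\ell)$ segments and all degrees in $R_i$ are close to their means.

In both cases, each vertex outside $U_{i+1}$ has many more edges in $R_i$ than there are paths ending at it. Extend every such end by an edge of $R_i$ to a new vertex. By parity, an even number of edges of $R_i$ remain at each vertex of $U_i\sm U_{i+1}$. Pair them into paths of length $2$. All these paths are the items.

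Next assign each item to its own request of level $i$. Items made from segments get long requests, and the others get short ones. An item must be disjoint from the request ends and other items of its copy.

For $i=0$, we also require that the at most two vertices of the item outside $U_1$ lie in $W_w$. This holds for at least $\eps N/200$ copies. Only $O(\kappa_1N)$ copies already use a vertex of the item, and there are far fewer items than requests. So a greedy assignment succeeds.

For $i\ge1$, there are at most $(b_i-e_{i+1})/(\ell-\ell')+2|U_i|$ segments. So the long requests outnumber them by at least $\rho e_{i+1}/2\ell$. The short requests outnumber the other items by at least $\sigma|U_i||U_{i+1}|$. At most $3\ell|U_i|$ of the $M|U_i|$ copies already use a vertex of a given item. As $M$ and $m_0$ are large, these copies have fewer requests than the surplus, and again a greedy assignment succeeds.

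Place each item inside its request, with a gap of length at least $L$ on both sides and with the correct parity. Fill these gaps, and the requests with no item, by Lemma \ref{greedy}(i) in $G'[U_{i+1}]$, with new vertices outside $U_{i+2}$. The number of missing edges is $e_{i+1}-b_{i+1}\approx\rho e_{i+1}$. At most $\rho|U_{i+1}|$ of them belong to any one copy or are at any one vertex. So the lemma applies, and the required properties hold for the next level.

Finally, $b_t$ edges remain, all inside $U_t$, and $b_t$ leaves are missing. By the last part of Lemma \ref{greedy}, we can orient these edges so that each out-degree equals the number of missing leaves at that vertex. These leaves belong to distinct copies, and each of those copies meets $U_t$ only in the parent. So any assignment of arcs to leaves at each vertex completes the decomposition of $G'$.

In every case $G$ decomposes into copies of $T$. This contradiction proves Theorems \ref{main} and \ref{main2}.\qed

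\section{Concluding remarks}

We have not proved the Graham--H\"aggkvist conjecture for sparse graphs. Our argument uses density to obtain boundedly many clusters, each with bounded mixing time. Graham and H\"aggkvist also conjectured that every $n$-regular \emph{bipartite} graph decomposes into copies of any tree with $n$ edges. That version is not covered either. In our setting a copy occupies at most about half of the vertices near it, and Lemma \ref{ideal}(iii) and Case L rely on this room. The same lack of room is one of the obstacles in Gy\'arf\'as's tree packing conjecture.

\end{document}
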